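\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\newtheorem{fact}[definition]{Fact}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathcal C}
\newcommand{\cont}{\mathfrak c}
\newcommand{\res}{\restriction}

\title{Higher Dimensional Partition Relations from Saturated Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2010 \emph{MSC}.} 03E02, 03E55, 60G09}

\begin{document}
\maketitle

\begin{abstract}
We characterize the partition relations with countable targets that hold at the continuum when there is a real-valued measurable cardinal $\kappa\le\cont$. They are exactly the relations that hold for continuous colorings of the Cantor set, so every such relation that can be forced is already true. In particular, Galvin's conjecture holds in all dimensions. A part of the theorem holds for every cardinal $\kappa$ carrying a saturated ideal. It yields the Erd\H{o}s--Rado relation $\kappa\to(\alpha,n)^3$ for all countable $\alpha$ and finite $n$, and it answers a question of Komj\'ath, Leader, Russell, Shelah, Soukup and Vidny\'anszky on monochromatic sumsets.
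\end{abstract}

\section{Introduction and preliminaries}

Recall that $\lambda\to(\alpha,\beta)^d$ asserts that every $\chi:[\lambda]^d\to 2$ has a $0$-homogeneous set of order type $\alpha$ or a $1$-homogeneous set of order type $\beta$. By Sierpi\'nski's example, a coloring of the continuum $\cont$ need not have an uncountable homogeneous set, so one looks for countable homogeneous sets with as much structure as possible. For pairs this works in ZFC. Baumgartner and Hajnal \cite{BH} found homogeneous sets of every countable order type. Galvin conjectured that every finite coloring of $[\mathbb R]^2$ takes at most two values on some topological copy of $\mathbb Q$. This was proved from large cardinals by Raghavan and Todorcevic \cite{RT1}, and then outright by Inamdar \cite{Inamdar}.

Much less is known in higher dimensions, as the following three problems illustrate.
\begin{enumerate}
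\item Does $\cont\to(\alpha,n)^3$ hold for all $\alpha<\omega_1$ and $n<\omega$? This problem, with its versions for $\omega_1$ and for the real line, goes back to Erd\H{o}s and Rado \cite{ER}. Extending work of Milner and Prikry \cite{MP}, Jones \cite{Jones} proved the relation for $\alpha=\omega\cdot2+1$.
\item Does every finite coloring of $[\mathbb R]^d$ take at most $d!(d-1)!$ values on some topological copy of $\mathbb Q$? This is Galvin's conjecture in dimension $d$. The number cannot be lowered, and the statement fails if $\cont\le\aleph_{d-2}$ \cite{RT2}.
\item Is every finite coloring of $\mathbb R$ constant on $X+X$ for some infinite $X$? This fails if $\cont<\aleph_\omega$ \cite{HLS}, but it is consistent \cite{KLRSSV,Zhang}. Problem 3.3 of \cite{KLRSSV} asks whether it holds when $\cont$ is real-valued measurable.
\end{enumerate}
Positive results of this strength have been obtained in particular forcing extensions, above all in Shelah's model for canonical partition relations \cite{Sh288}.

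Todorcevic and Zhang \cite{TZ} propose to derive higher dimensional Ramsey statements from a saturated ideal, with no information about how the universe was constructed. They do so for the partition hypotheses of Bannister, Bergfalk, Moore and Todorcevic, assuming that the quotient algebra satisfies higher dimensional chain conditions. Here we carry out this program for all partition relations with countable targets at once. We need some definitions to state the results.

\begin{definition}
Ideals on an uncountable cardinal $\kappa$ are assumed to be proper and $\kappa$-complete and to contain all singletons. An ideal is \emph{$\gamma$-saturated} if its quotient algebra has no antichain of size $\gamma$. We call it \emph{saturated} if it is $\gamma$-saturated for some $\gamma<\kappa$.

The cardinal $\kappa$ is \emph{real-valued measurable} if there is a $\kappa$-additive probability measure on $P(\kappa)$ vanishing on singletons. The null ideal of such a measure is $\omega_1$-saturated.
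\end{definition}

\begin{definition}
A \emph{coloring} of an ordinal $\lambda$ is a map $c:[\lambda]^{<\omega}\to\omega^\omega$. If $e:\alpha\to\lambda$ is increasing, $c\circ e$ denotes the coloring $s\mapsto c(e''s)$ of $\alpha$.

For $\alpha<\omega_1$ the colorings of $\alpha$ form a Polish space. A \emph{target} on $\alpha$ is an analytic subset $\C$ of this space. We write
$$\lambda\to\C$$
if for every coloring $c$ of $\lambda$ there is an increasing $e:\alpha\to\lambda$ with $c\circ e\in\C$.
\end{definition}

All ordinary and square bracket relations with finite exponent, countably many colors and countable goals have this form. Since the values lie in $\omega^\omega$, a target can also impose topological conditions.

\begin{definition}
A \emph{continuous coloring} is a map $f$ from the finite injective sequences of elements of $2^\omega$ to $\omega^\omega$ which is continuous on the sequences of each length. For an injection $e:\alpha\to2^\omega$, let $f\circ e$ be the coloring
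$$\{\xi_0<\dots<\xi_{k-1}\}\mapsto f(e(\xi_0),\dots,e(\xi_{k-1})).$$
A target $\C$ on $\alpha$ is
\begin{enumerate}
\item \emph{unavoidable} if for every continuous coloring $f$ there is an injection $e:\alpha\to2^\omega$ with $f\circ e\in\C$;
\item \emph{increasingly unavoidable} if $e$ can always be chosen lexicographically increasing.
\end{enumerate}
\end{definition}

In (2) only the values of $f$ on increasing sequences matter.

A continuous coloring, combined with a well-ordering of $2^\omega$, gives a coloring of $\cont$. Sierpi\'nski's example is the simplest one. Our main result says that, in the presence of a real-valued measurable cardinal, there are no other obstructions.

\begin{theorem}\label{theorem: main}
If $\kappa$ is real-valued measurable, then $\kappa\to\C$ for every unavoidable target $\C$. If moreover $\kappa\le\cont$, then the following are equivalent for every target $\C$:
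\begin{enumerate}
\item $\kappa\to\C$;
\item $\cont\to\C$;
\item some forcing extension satisfies ``$\cont\to\C$'';
\item $\C$ is unavoidable.
\end{enumerate}
\end{theorem}

For increasing embeddings, saturation alone is enough. No further chain condition on the quotient is needed.

\begin{theorem}\label{theorem: saturated}
If $\kappa$ carries a saturated ideal, then $\kappa\to\C$ for every increasingly unavoidable target $\C$.
\end{theorem}

These theorems reduce the three problems to the Ramsey theory of perfect sets.

\begin{theorem}\label{theorem: applications}
Suppose that $\kappa$ carries a saturated ideal. Let $\alpha<\omega_1$ and $2\le d,n<\omega$.
\begin{enumerate}
\item $\kappa\to(\alpha,n)^3$. If $\kappa\le\cont$, then also $(\mathbb R,<)\to(\alpha,n)^3$.
\item Every finite coloring of $[\kappa]^d$ takes at most $(d-1)!$ values on some set of order type $\alpha$.
\item If $\kappa\le\cont$, then every finite coloring of $\mathbb R$ is constant on $X+X$ for some infinite $X\subset\mathbb R$.
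\item If $\kappa$ is real-valued measurable and $X\subset\mathbb R$ has size at least $\kappa$, then every finite coloring of $[X]^d$ takes at most $d!(d-1)!$ values on some subset of $X$ homeomorphic to $\mathbb Q$.
\end{enumerate}
\end{theorem}

Thus a real-valued measurable $\kappa\le\cont$ gives positive answers to all three problems, and (3) solves \cite[Problem 3.3]{KLRSSV}. Part (1) completes the list of ordinary two-color relations with countable goals at such a continuum (Corollary \ref{cor: list}). We do not settle the Erd\H{o}s--Rado problem for $\omega_1$.

The proofs take place in a collapse extension of $V$. There we attach a generic ultrafilter for a Fubini power of the ideal to each finite sequence from $2^\omega$, continuously and coherently. A coloring of $\kappa$ then induces a continuous coloring, and any well-ordered part of it is realized in a well-founded iterated ultrapower. For a measure, Kallenberg's extension theorem for contractable random arrays lets us do this for all orderings of the sequence simultaneously.

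The paper is arranged as follows:
\begin{enumerate}
\item Section \ref{section: systems} shows how to return from generic ultrafilters to $V$;
\item Section \ref{section: splitting} constructs the continuous family and proves Theorem \ref{theorem: saturated};
\item Section \ref{section: measure} proves Theorem \ref{theorem: main};
\item Section \ref{section: Ramsey} derives Theorem \ref{theorem: applications};
\item Section \ref{section: questions} lists open questions.
\end{enumerate}

We first record some facts about Fubini powers and absoluteness. Let $J$ be a $\gamma$-saturated ideal on $\kappa$, where $\gamma<\kappa$. By Ulam's theorem $\kappa$ is weakly inaccessible, so we may assume that $\gamma$ is regular and uncountable. Let $J^0=\{\emptyset\}$, and for $X\subset\kappa^{k+1}$ put
$$X\in J^{k+1}\iff\{\xi<\kappa: X_\xi\notin J^k\}\in J,$$
where $X_\xi$ is the section of $X$ at $\xi$. For a finite linear order $s$ we identify $\kappa^s$ with $\kappa^{|s|}$. The words \emph{null}, \emph{positive} and \emph{conull} refer to these ideals. If $t\subset s$ and $A\subset\kappa^t$, the \emph{cylinder} over $A$ is $\{a\in\kappa^s:a\res t\in A\}$.

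\begin{lemma}\label{lemma: Fubini}
\begin{enumerate}
\item $J^k$ is $\kappa$-complete, and the set of increasing sequences is conull.
\item $X\subset\kappa^k\times\kappa^l$ is null iff $\{a\in\kappa^k:X_a\notin J^l\}$ is null.
\item A set is null iff the cylinder over it is null.
\item $J^k$ is $\gamma$-saturated.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow by induction on $k$, and (3) follows from (2) by adding one coordinate at a time.

For (4), assume that $J^k$ is $\gamma$-saturated and that $\langle X^\nu:\nu<\gamma\rangle$ is an antichain for $J^{k+1}$. By $\kappa$-completeness we may assume that these sets are disjoint. For each $\xi<\kappa$ there is $h(\xi)<\gamma$ such that $X^\nu_\xi$ is null whenever $\nu\ge h(\xi)$. Fewer than $\gamma$ fibers of $h$ are positive, so there is $\nu<\gamma$ with $h\le\nu$ on a conull set. Then $X^\nu$ is null, a contradiction.
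\end{proof}

\begin{fact}[Solovay \cite{Solovay}]\label{fact: precipitous}
A saturated ideal is precipitous, that is, its generic ultrapowers are well-founded.
\end{fact}

\begin{lemma}\label{lemma: absolute}
Both kinds of unavoidability are absolute between $V$ and its forcing extensions.
\end{lemma}

\begin{proof}
Fix an enumeration of $\alpha$ and a code for $\C$. Continuous colorings are coded by the members of a coanalytic set of reals. Given such a code, the existence of a suitable $e$ is a $\mathbf\Sigma^1_1$ statement. So both properties are $\mathbf\Pi^1_2$, and Shoenfield's theorem applies.
\end{proof}

\section{Generic systems}\label{section: systems}

Fix a saturated ideal $J$ on $\kappa$. The objects defined in this section live in forcing extensions of $V$.

\begin{definition}
An ultrafilter on $P(\kappa^k)^V$ is \emph{generic} if it consists of positive sets and meets every family in $V$ that is dense in the positive sets.

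A \emph{generic system} on an ordinal $\alpha$ is a sequence $U=\langle U_s:s\in[\alpha]^{<\omega}\rangle$ such that
\begin{enumerate}
\item $U_s$ is a generic ultrafilter on $P(\kappa^s)^V$;
\item for $t\subset s$, a set belongs to $U_t$ iff the cylinder over it belongs to $U_s$.
\end{enumerate}
\end{definition}

Only the individual $U_s$ are required to be generic. The ultrapowers $\mathrm{Ult}(V,U_s)$, formed with functions from $V$, make up a directed system of elementary embeddings. We denote its direct limit by $\mathrm{Ult}(V,U)$. The next lemma is Gaifman's argument for iterated ultrapowers \cite{Gaifman}, as adapted to generic iterations by Woodin \cite{Woodin}.

\begin{lemma}\label{lemma: wellfounded}
If $U$ is a generic system on an ordinal, then $\mathrm{Ult}(V,U)$ is well-founded.
\end{lemma}

\begin{proof}
A \emph{witness} for a pair of ordinals $(\alpha,\eta)$ consists of a generic system on $\alpha$ and functions $h_i:\kappa^{s_i}\to\eta$, for $i<\omega$, each in $V$, which represent a descending sequence in the limit ultrapower. Call $(\alpha,\eta)$ \emph{bad} if some forcing adds a witness.

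Once a large enough rank initial segment of the ground model is countable, the existence of a witness is a $\Sigma^1_1$ statement about a real coding that segment. Hence the following holds.
\begin{enumerate}
\item[$(*)$] Let $N$ be an inner model with a saturated ideal. If a witness over $N$ exists in the ambient universe, then $N$ satisfies that the pair is bad.
\end{enumerate}
Indeed, take $H$ generic over the ambient universe for a large collapse. By $\Sigma^1_1$ absoluteness there is a witness in $N[H]$.

Suppose that the lemma fails. Let $(\alpha,\eta)$ be the lexicographically least bad pair, and work in an extension with a witness $U,\langle h_i:i<\omega\rangle$. Clearly $\alpha>0$. For $\beta<\alpha$, the limit ultrapower by $U\res[\beta]^{<\omega}$ is well-founded by minimality. Let $N_\beta$ be its transitive collapse and let $j_\beta:V\to N_\beta$ be the embedding.

For finite $t\subset\alpha\setminus\beta$ define an ultrafilter $U'_t$ on $P(j_\beta(\kappa)^t)^{N_\beta}$ as follows. For finite $s\subset\beta$ and $h:\kappa^s\to P(\kappa^t)$ in $V$, put
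$$[h]\in U'_t\iff\{(a,b):b\in h(a)\}\in U_{s\cup t}.$$
We claim that $U'_t$ is generic over $N_\beta$ for the Fubini power of $j_\beta(J)$. A dense family in $N_\beta$ has the form $[D]$, where $D(a)$ is dense for every $a\in\kappa^s$. By Lemma \ref{lemma: Fubini}(2), the positive sets $Y\subset\kappa^{s\cup t}$ such that every nonempty section $Y_a$ lies in $D(a)$ are dense. So some such $Y$ belongs to $U_{s\cup t}$, and then $[a\mapsto Y_a]\in[D]\cap U'_t$.

Thus $U'$ is a generic system over $N_\beta$, indexed by a set of order type $\alpha'\le\alpha$. Regarding a function $h(a,b)$ as $a\mapsto h(a,\cdot)$ gives an isomorphism $\mathrm{Ult}(V,U)\simeq\mathrm{Ult}(N_\beta,U')$.

If $\alpha=\beta+1$, this model is well-founded by Fact \ref{fact: precipitous} applied in $N_\beta$, a contradiction. So $\alpha$ is a limit, and we can choose $\beta<\alpha$ with $s_0\subset\beta$. Let $\eta'<j_\beta(\eta)$ be the ordinal of $N_\beta$ represented by $h_0$. Then $U'$ and $\langle h_i:i\ge1\rangle$ give a witness for $(\alpha',\eta')$ over $N_\beta$. By $(*)$, this pair is bad in $N_\beta$. But it precedes $(j_\beta(\alpha),j_\beta(\eta))$, which by elementarity is the least bad pair of $N_\beta$.
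\end{proof}

Let $c\in V$ be a coloring of $\kappa$ and let $G$ be a generic ultrafilter on $P(\kappa^k)^V$. By countable completeness of $J^k$, for each $m$ there is a unique $l$ with
$$\{a\in\kappa^k: a\text{ is increasing and }c(\mathrm{ran}(a))(m)=l\}\in G.$$
Define $c(G)\in\omega^\omega$ by $c(G)(m)=l$.

\begin{proposition}\label{prop: realize}
Let $\C$ be a target on $\alpha<\omega_1$ and let $c$ be a coloring of $\kappa$. Suppose that some forcing extension contains a generic system $U$ on $\alpha$ such that the coloring $s\mapsto c(U_s)$ belongs to $\C$. Then in $V$ there is an increasing $e:\alpha\to\kappa$ with $c\circ e\in\C$.
\end{proposition}

\begin{proof}
Write $\C$ as the projection of a closed set $F$, and enumerate $\alpha$. Give $\kappa$ the discrete topology. The pairs $(e,w)\in\kappa^\alpha\times\omega^\omega$ such that $e$ is increasing and $(c\circ e,w)\in F$ form a closed set. They are the branches of a tree $T(c)$ of finite approximations, whose definition from $c$, the enumeration and a code for $F$ is absolute.

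Let $j:V\to N$ be the embedding into the transitive collapse of $\mathrm{Ult}(V,U)$, which exists by Lemma \ref{lemma: wellfounded}. A function in $V$ with countable range is constant on a set in $U_s$. Hence $j$ fixes $\alpha$, its enumeration and the code for $F$, and $j(T(c))=T(j(c))$.

For $\xi<\alpha$ let $e^*(\xi)<j(\kappa)$ be represented by the identity function on $\kappa^{\{\xi\}}$. By \L o\'s's theorem, $e^*$ is increasing and $(j(c)\circ e^*)(s)=c(U_s)$ for all $s$. So $j(T(c))$ has a branch in the extension. As $N$ is transitive, it contains no rank function for this tree. By elementarity, $T(c)$ has a branch in $V$.
\end{proof}

\section{Splitting families}\label{section: splitting}

Let $W$ be a forcing extension of $V$ in which $(2^\kappa)^V$ is countable. We treat the two main theorems together. A finite sequence from a linear order is called \emph{admissible} if it is increasing (the \emph{ordered case}), or if it is injective (the \emph{symmetric case}).

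A \emph{cover} of $\kappa^k$ is a family in $V$ that, in $V$, consists of fewer than $\kappa$ subsets of $\kappa^k$ and has conull union. There are only countably many covers in $W$.

\begin{remark}\label{remark: covers}
Suppose that $G\subset P(\kappa^k)^V$ meets every cover and that all finite intersections of its members are positive. Then $G$ is a generic ultrafilter. It is an ultrafilter because each pair $\{A,\kappa^k\setminus A\}$ is a cover. It is generic because every dense family contains a maximal antichain, which is a cover by Lemma \ref{lemma: Fubini}(4).
\end{remark}

\begin{definition}
A \emph{requirement} on a finite linear order $s$ is a pair $(t,A)$, where $t$ is an admissible sequence from $s$ and $A\in P(\kappa^{|t|})^V$. A map $a$ into $\kappa$ \emph{satisfies} it if $a\circ t\in A$.

A \emph{splitting family} is a collection $\Gamma$ of pairs $(s,p)$, where $p$ is a finite set of requirements on $s$. We ask that $\Gamma$ be closed under order isomorphisms and contain every $(s,\emptyset)$, and that the following hold for each $(s,p)\in\Gamma$.
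\begin{enumerate}
\item[(S1)] If $t$ is admissible and $\mathcal A$ is a cover of $\kappa^{|t|}$, then $(s,p\cup\{(t,A)\})\in\Gamma$ for some $A\in\mathcal A$.
\item[(S2)] If $t$ is admissible, then the set of all $a\circ t$, where $a:\mathrm{ran}(t)\to\kappa$ satisfies every $(t',A)\in p$ with $t'$ a subsequence of $t$, is positive.
\item[(S3)] Let $v\in s$, and form $s'$ by replacing $v$ with two adjacent points $v_0<v_1$. Let $p^i$ be the result of substituting $v_i$ for $v$ in $p$. Then $(s',p^0\cup p^1)\in\Gamma$.
\end{enumerate}
\end{definition}

Building a perfect set by repeatedly splitting one point of a finite configuration is familiar from Shelah's work on Borel sets with large squares \cite{Sh522}. We use it to build the generic ultrafilters themselves.

\begin{lemma}\label{lemma: fusion}
Suppose that $W$ contains a splitting family. Then in $W$ one can assign to each admissible sequence $x$ from $2^\omega$ a generic ultrafilter $G_x$ on $P(\kappa^{|x|})^V$, so that
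\begin{enumerate}
\item if $y$ is a subsequence of $x$, then $A\in G_y$ iff the cylinder over $A$ belongs to $G_x$;
\item for each $A$, the set $\{x:A\in G_x\}$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate the covers as $\langle\mathcal A_i:i<\omega\rangle$. Order $2^m$ lexicographically. We construct $p_m$ with $(2^m,p_m)\in\Gamma$, starting from $p_0=\emptyset$.

Given $p_m$, apply (S3) to each $v\in2^m$ in turn, with $v_i=v^\frown i$. The result contains $(t',A)$ whenever $(t,A)\in p_m$ and $t'$ is obtained by extending each term of $t$ by one digit. Now apply (S1) finitely many times. We obtain $p_{m+1}$ such that, for each $i\le m$ and each admissible $t$ from $2^{m+1}$ of the appropriate length, $(t,A)\in p_{m+1}$ for some $A\in\mathcal A_i$.

For admissible $x$, let $x\res m$ be the termwise restriction. It is admissible for all large $m$. Put
$$G_x=\{A:(x\res m,A)\in p_m\text{ for some }m\}.$$
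If $(x\res m,A)\in p_m$, then the same holds for all larger $m$. So (S2) shows that finite intersections of members of $G_x$ are positive. Also $G_x$ meets every cover, so it is generic by Remark \ref{remark: covers}.

Let $y$ be a subsequence of $x$ and let $A\in G_y$. By (S2), the complement of the cylinder over $A$ is not in $G_x$. Since $G_x$ and $G_y$ are ultrafilters, (1) follows. Clause (2) is immediate from the definition.
\end{proof}

\begin{proposition}\label{prop: transfer}
Suppose that $W$ contains a splitting family. In the symmetric case, $\kappa\to\C$ for every unavoidable $\C$. In the ordered case, $\kappa\to\C$ for every increasingly unavoidable $\C$.
\end{proposition}

\begin{proof}
Let $\C$ be a target on $\alpha$ and let $c\in V$ be a coloring of $\kappa$. In $W$ put $f(x)=c(G_x)$. This map is continuous by Lemma \ref{lemma: fusion}(2). By Lemma \ref{lemma: absolute}, there is in $W$ an injection $e:\alpha\to2^\omega$, increasing in the ordered case, with $f\circ e\in\C$.

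For $s=\{\xi_0<\dots<\xi_{k-1}\}\subset\alpha$, the sequence $x=(e(\xi_0),\dots,e(\xi_{k-1}))$ is admissible. Let $U_s=G_x$. By Lemma \ref{lemma: fusion}(1), $U$ is a generic system on $\alpha$, and $c(U_s)=(f\circ e)(s)$. Apply Proposition \ref{prop: realize}.
\end{proof}

It remains to find splitting families. In the ordered case, (S3) amounts to the following weak higher dimensional chain condition, which every saturated ideal satisfies.

\begin{lemma}\label{lemma: split}
If $X\subset\kappa^k\times\kappa\times\kappa^l$ is positive, then so is
$$X'=\{(a,\xi,\xi',b):(a,\xi,b)\in X\text{ and }(a,\xi',b)\in X\}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lemma: Fubini}(2) we may work in each positive section $X_a$ separately, so assume $k=0$. The set $B=\{\xi:X_\xi\notin J^l\}$ is positive. Suppose that $X'$ is null. After removing a null set from $B$, we may assume that
$$Z_\xi=\{\xi':X_\xi\cap X_{\xi'}\notin J^l\}$$
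is null for every $\xi\in B$. By $\kappa$-completeness, choose $\xi_\nu\in B\setminus\bigcup_{\nu'<\nu}Z_{\xi_{\nu'}}$ for $\nu<\gamma$. The sets $X_{\xi_\nu}$ form an antichain of size $\gamma$, contrary to Lemma \ref{lemma: Fubini}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: saturated}]
Consider the ordered case. Let $X(s,p)$ be the set of $a\in\kappa^s$ that satisfy all requirements in $p$, and let $\Gamma$ consist of the pairs for which $X(s,p)$ is positive.

By Lemma \ref{lemma: Fubini}(3), the cylinders over the members of a cover have conull union. By $\kappa$-completeness, one of them meets $X(s,p)$ in a positive set. This gives (S1). The cylinder over the set in (S2) contains $X(s,p)$, which gives (S2). Finally, (S3) is Lemma \ref{lemma: split}. Now apply Proposition \ref{prop: transfer}.
\end{proof}

\section{Real-valued measurable cardinals}\label{section: measure}

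In the symmetric case, a single $p$ may contain requirements on both $(u,v)$ and $(v,u)$. Only increasing sequences matter for Fubini powers, so such a $p$ cannot be interpreted by a positive subset of $\kappa^s$. We interpret it in a probability space instead.

Consider a random array $(Y_t)$ with values in a Polish space. If $t$ ranges over the finite increasing sequences from $\omega$, the array is \emph{contractable} if $(Y_{\pi\circ t})$ has the same law as $(Y_t)$ for every increasing $\pi:\omega\to\omega$. If $t$ ranges over all finite injective sequences, the array is \emph{exchangeable} if the same holds for every permutation $\pi$.

\begin{fact}[Kallenberg \cite{Kal92}, see also {\cite[Chapter 7]{KalBook}}]\label{fact: Kallenberg}
For every contractable array there is an exchangeable array whose restriction to the increasing sequences has the law of the given array.
\end{fact}

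Let $\mu$ witness that $\kappa$ is real-valued measurable and let $J$ be its null ideal. In $V$ define countably additive probability measures $\mu^k$ on $P(\kappa^k)$ by
$$\mu^{k+1}(X)=\int\mu^k(X_\xi)\,d\mu(\xi).$$
The null ideal of $\mu^k$ is $J^k$. Integrating over a variable that does not occur has no effect, so a set and the cylinder over it have the same measure.

\begin{lemma}\label{lemma: array}
In $W$ there is an exchangeable array $(Y_t)$, with $Y_t$ a random subset of $P(\kappa^{|t|})^V$, which has the following property. If $t_0,\dots,t_{r-1}$ are increasing sequences from $k$, then the events ``$A_i\in Y_{t_i}$'', for $i<r$, have the same joint law as the sets $\{a\in\kappa^k:a\circ t_i\in A_i\}$ have under $\mu^k$.
\end{lemma}

\begin{proof}
Each $P(\kappa^k)^V$ is countable in $W$. So the families $(Y_t)$ indexed by increasing sequences form a Cantor space, whose clopen algebra is generated by the sets ``$A\in Y_t$''.

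Assign to a Boolean combination of these sets the $\mu^k$-measure of the same combination of the sets $\{a\in\kappa^k:a\circ t\in A\}$, where $k$ is large. Since passing to cylinders preserves measure, the value does not depend on $k$. For the same reason, it does not change when every $t$ is replaced by $\pi\circ t$ for a fixed increasing $\pi$. A finitely additive probability on the clopen sets of a Cantor space extends uniquely to a Borel probability. We obtain a contractable array, and Fact \ref{fact: Kallenberg}, applied in $W$, extends it.
\end{proof}

\begin{lemma}\label{lemma: symmetric}
$W$ contains a splitting family for the symmetric case.
\end{lemma}

\begin{proof}
Given $(s,p)$, identify $s$ with a subset of $\omega$ by any injection. Let $E(p)$ be the event that $A\in Y_t$ for all $(t,A)\in p$. By exchangeability, its probability does not depend on the injection. Let $\Gamma$ consist of the pairs for which this probability is positive.

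For (S1), let $\mathcal A$ be a cover of $\kappa^k$, where $k=|t|$. In $V$ choose a countable subfamily $\{A_i:i<\omega\}$ whose union has maximal measure. Every member of $\mathcal A$ is contained in this union up to a null set. By $\kappa$-completeness of $J^k$, the union has measure $1$. The variable $Y_t$ has the law of $Y_{(0,\dots,k-1)}$, so the probability that $A_i\in Y_t$ for some $i<m$ is $\mu^k(\bigcup_{i<m}A_i)$, which tends to $1$. Hence one of the events ``$A_i\in Y_t$'' meets $E(p)$ with positive probability.

For (S2), choose the injection so that $t=(0,\dots,k-1)$. All subsequences of $t$ are then increasing. By Lemma \ref{lemma: array}, the $\mu^k$-measure of the set in (S2) is at least the probability of $E(p)$.

For (S3), let $E_i$, for $i\in\omega\setminus s$, be the event obtained from $E(p)$ by substituting $i$ for $v$. These infinitely many events all have the same positive probability. So $E_i\cap E_{i'}$ has positive probability for some $i\ne i'$. When $v_0,v_1$ are identified with $i,i'$, this event is $E(p^0\cup p^1)$.
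\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
The first assertion follows from Lemma \ref{lemma: symmetric} and Proposition \ref{prop: transfer}. It gives (4)$\Rightarrow$(1). The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are trivial.

Assume (3) and work in the extension. Fix a bijection $b:\cont\to2^\omega$. For any continuous coloring $f$, the relation $\cont\to\C$ applied to $f\circ b$ gives $e$ with $f\circ(b\circ e)\in\C$. So $\C$ is unavoidable in the extension, and by Lemma \ref{lemma: absolute} it is unavoidable in $V$.
\end{proof}

\section{Applications to partition problems}\label{section: Ramsey}

For distinct $x,y\in2^\omega$, let $\Delta(x,y)$ be the first place where they differ. The \emph{pattern} of $x_0<\dots<x_{d-1}$ is the relative order of the $d-1$ numbers $\Delta(x_i,x_{i+1})$.

\begin{fact}[Blass \cite{Blass}]\label{fact: Blass}
For every continuous finite coloring of the increasing $d$-tuples from a perfect subset of $2^\omega$, there is a perfect subset $P$ such that
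\begin{enumerate}
\item for each increasing tuple from $P$, the numbers $\Delta(x_i,x_{i+1})$ are distinct;
\item the color of an increasing $d$-tuple from $P$ depends only on its pattern.
\end{enumerate}
In particular, at most $(d-1)!$ colors occur on $P$.
\end{fact}

Every perfect set has subsets of all countable order types. When a number $r$ of colors is fixed, we write $\bar h(s)=\min\{h(s)(0),r-1\}$ for a coloring or a continuous coloring $h$. Any $r$-valued function on finite subsets of $\kappa$ has the form $\bar c$. All targets below are Borel.

\begin{proof}[Proof of Theorem \ref{theorem: applications}(1) and (2)]
We may assume that $\alpha$ is infinite. By Fact \ref{fact: Blass}, the target consisting of those $h$ for which $\bar h$ takes at most $(d-1)!$ values on $[\alpha]^d$ is increasingly unavoidable. So (2) follows from Theorem \ref{theorem: saturated}.

For (1), let $r=2$. Let $\C$ consist of those $h$ such that either $\bar h$ is $0$ on $[\alpha]^3$, or $\bar h$ is $1$ on all triples from some $n$-element set. Given a continuous $f$, take $P$ from Fact \ref{fact: Blass} for $\bar f$ and $d=3$. If both patterns have color $0$, any subset of $P$ of type $\alpha$ works.

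Suppose that one pattern has color $1$. Consider a sequence in $P$ that converges monotonically to some $x$, with $\Delta(x_i,x)$ strictly increasing. All its triples have the same pattern, and the two directions of convergence give the two patterns. So $P\setminus\{\max P\}$ contains a $1$-homogeneous set of size $n$. Extend it upwards to a subset of $P$ of type $\alpha$. Thus $\C$ is increasingly unavoidable, and $\kappa\to(\alpha,n)^3$.

Now let $\kappa\le\cont$, and suppose that $\chi:[\mathbb R]^3\to2$ has no $1$-homogeneous set of size $n$. Fix distinct reals $x_\xi$ for $\xi<\kappa$. Give $\xi<\eta<\zeta$ color $1$ if at least one of the following holds:
\begin{itemize}
\item the sequence $x_\xi,x_\eta,x_\zeta$ is not monotone;
\item $\chi\{x_\xi,x_\eta,x_\zeta\}=1$;
\item $\chi\{-x_\xi,-x_\eta,-x_\zeta\}=1$.
\end{itemize}
Any sequence of five distinct reals has a monotone subsequence of length three. By the finite Ramsey theorem, the sizes of the $1$-homogeneous sets therefore have a finite bound. So there is a $0$-homogeneous $H\subset\kappa$ of type $\alpha$. The sequence $\langle x_\xi:\xi\in H\rangle$ is monotone. Either it or its negative enumerates a set of reals of type $\alpha$ that is $0$-homogeneous for $\chi$.
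\end{proof}

The negative relations in the next corollary are classical. We include their short proofs.

\begin{corollary}\label{cor: list}
Suppose that some $\kappa\le\cont$ carries a saturated ideal. Let $3\le d<\omega$ and $d<\beta\le\alpha<\omega_1$. Then $\cont\to(\alpha,\beta)^d$ iff either $\alpha\le\omega+1$, or $d=3$ and $\beta$ is finite.
\end{corollary}

\begin{proof}
The positive relations follow from $\omega_1\to(\omega+1,\omega+1)^d$ \cite{ER} and Theorem \ref{theorem: applications}(1).

For the negative ones, fix distinct $x_\xi\in2^\omega$ for $\xi<\cont$. Given $\xi_0<\dots<\xi_{d-1}$, put $\delta_i=\Delta(x_{\xi_i},x_{\xi_{i+1}})$. For $d=3$, assign color $1$ iff $\delta_0>\delta_1$. There is no infinite $1$-homogeneous set. For $d\ge4$, assign color $1$ iff $\delta_{d-4}<\delta_{d-3}>\delta_{d-2}$. There is no $1$-homogeneous set of size $d+1$, since its first $d$ and last $d$ elements would give opposite inequalities.

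In a set of type $\omega+2$, the reals indexed by the first $\omega$ elements have a subsequence converging to some $x$, with $\Delta(\cdot,x)$ strictly increasing. One of the last two elements, say $\eta$, has $x_\eta\ne x$. Any $d-1$ sufficiently late indices of the subsequence, together with $\eta$, receive color $1$.
\end{proof}

The next proof uses the coefficient patterns of Leader and Russell \cite{LR}, arranged in blocks as in \cite{KLRSSV,Zhang}.

\begin{proof}[Proof of Theorem \ref{theorem: applications}(3)]
Let $\chi:\mathbb R\to r$, and fix reals $b_\xi$, for $\xi<\kappa$, that are linearly independent over $\mathbb Q$. Choose a coloring $c$ of $\kappa$ such that, for $l\le r$,
$$\bar c\{\xi_0<\dots<\xi_{r+l-1}\}=\chi\Bigl(\,2\sum_{i<2l}b_{\xi_i}+4\sum_{2l\le i<r+l}b_{\xi_i}\Bigr).$$

Identify $\alpha=(\omega+1)\cdot r$ with the set of pairs $(j,i)$, for $j<r$ and $i\le\omega$, ordered lexicographically. The pairs with first coordinate $j$ form the $j$-th \emph{block}. An \emph{$l$-candidate} is a set consisting of
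\begin{itemize}
\item two points $(j,i_j)<(j,i'_j)$ for each $j<l$, where $i_0\le\dots\le i_{l-1}$;
\item one point from each of the other blocks.
\end{itemize}
Let $\C$ consist of those $h$ such that, for each $l\le r$, $\bar h$ is constant on the $l$-candidates.

We check that $\C$ is increasingly unavoidable. Given $f$, apply Fact \ref{fact: Blass} to $\bar f$ in the dimensions $r,\dots,2r$ successively, obtaining $P$. Choose points $x^0_\omega<\dots<x^{r-1}_\omega$ of $P$, each a limit of $P$ from the left. Then choose $x^j_i<x^j_\omega$ in $P$, for $i<\omega$, so that the numbers $\delta^j_i=\Delta(x^j_i,x^j_\omega)$
\begin{itemize}
\item exceed every $\Delta(x^{j'}_\omega,x^{j'+1}_\omega)$;
\item increase strictly with $(i,j)$ in the lexicographic order.
\end{itemize}
The map $(j,i)\mapsto x^j_i$ is increasing. In the image of an $l$-candidate, consecutive points from different blocks split at the fixed levels $\Delta(x^j_\omega,x^{j+1}_\omega)$. The pairs within blocks split at the higher levels $\delta^0_{i_0}<\dots<\delta^{l-1}_{i_{l-1}}$. So all $l$-candidates have the same pattern, as required.

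By Theorem \ref{theorem: saturated} there is $e$ with $c\circ e\in\C$. There are $r+1$ values of $l$ and only $r$ colors, so for some $l<k\le r$ the $l$-candidates and the $k$-candidates have the same color. Write $b^j_i=b_{e(j,i)}$, and for $i<\omega$ let
$$v_i=\sum_{j<l}(b^j_0+b^j_\omega)+2\sum_{l\le j<k}b^j_i+2\sum_{k\le j<r}b^j_\omega .$$
These reals are distinct. Each $\chi(2v_i)$ is the color of an $l$-candidate, and for $i<i'$ the value $\chi(v_i+v_{i'})$ is the color of a $k$-candidate. So $\chi$ is constant on $X+X$, where $X=\{v_i:i<\omega\}$.
\end{proof}

A lexicographically well-ordered subset of $2^\omega$ has isolated points, so the last application needs the symmetric case.

\begin{proof}[Proof of Theorem \ref{theorem: applications}(4)]
Let $\chi:[X]^d\to r$. Identify the irrationals with $\omega^\omega$, and choose distinct irrationals $x_\xi\in X$ for $\xi<\kappa$. Let $c$ be a coloring of $\kappa$ with $c\{\xi\}=x_\xi$ and $\bar c(s)=\chi\{x_\xi:\xi\in s\}$ for $|s|=d$.

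Let $\C$ consist of the colorings $h$ of $\omega$ such that
\begin{enumerate}
\item $\bar h$ takes at most $d!(d-1)!$ values on $[\omega]^d$;
\item for all $i,m<\omega$ there is $i'\ne i$ with $h\{i'\}\res m=h\{i\}\res m$.
\end{enumerate}
Given a continuous $f$, color each increasing $d$-tuple by the list of values of $\bar f$ on its $d!$ rearrangements. Let $P$ be given by Fact \ref{fact: Blass} for this coloring. Then $\bar f$ takes at most $d!(d-1)!$ values on the injective $d$-tuples from $P$. Let $e$ enumerate a countable dense subset of $P$ without repetition. Then $f\circ e$ satisfies (1), and it satisfies (2) because $f$ is continuous on singletons. So $\C$ is unavoidable.

By Theorem \ref{theorem: main} there is an increasing $e':\omega\to\kappa$ with $c\circ e'\in\C$. The set $\{x_{e'(i)}:i<\omega\}$ carries at most $d!(d-1)!$ colors. It is countable and has no isolated points, so by Sierpi\'nski's theor
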